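\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{enumerate}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\newcommand\lozengeend{\leavevmode\unskip\penalty9999\hbox{}\nobreak\hfill\quad\hbox{$\lozenge$}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bO}{\breve{\mathcal{O}}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\Fitt}{\mathrm{Fitt}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\tr}{\mathrm{tr}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
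\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ass}[thm]{Assumption}
\numberwithin{equation}{section}

\title[The Bloch--Kato formula at inert primes]{The Bloch--Kato formula for GU(2,1) and higher unitary groups at inert primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Abstract}

The conjecture of Bloch and Kato predicts both when a Selmer group is finite and what its order is. We study the order for standard $L$-functions of cohomological cusp forms on unitary groups of any rank $n\geq 3$, at the critical point next to the centre and at primes $p$ inert in the imaginary quadratic field. We assume a large residual image, and a sign condition which is automatic for GU(2,1). We bound the Selmer groups of ring class twists of split conductor by their complex $L$-values. For all but finitely many such $p$ we prove the exact formula, in equivariant form, for the twists of $p$-power order. No ordinarity hypothesis, Euler system or reciprocity law is needed.

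\tableofcontents

\section{Introduction}

Euler systems are now known for several Shimura varieties beyond the modular curve, among them the Picard modular surfaces attached to GU(2,1) and an imaginary quadratic field $E$ \cite{LSZ22}. They are hardest to apply at primes $p$ inert in $E$, where the critical twists have no Panchishkin subrepresentation. Manji \cite{Man24} uses Lubin--Tate theory to show that certain Bloch--Kato Selmer groups of an ordinary Picard modular form vanish when a locally analytic distribution does not. The link between that distribution and complex $L$-values is left conjectural, and his closing remark observes that the method cannot bound the order of a Selmer group.

This paper is about that order. Let $\Pi$ be a conjugate self-dual cuspidal representation of $\GL_n(\A_E)$ whose archimedean exponents are distinct non-zero integers, so that $L(1,\Pi)$ is a critical value. For $n=3$ these are twists of Picard modular forms. Let $T\subset V$ be a lattice in the associated $p$-adic representation. We twist by \emph{admissible} characters $\xi$, meaning ring class characters ramified only at split primes and trivial at the bad primes, and we put $\Sel(\xi)=H^1_f(E,V(\xi)/T(\xi))$. We write $v$ for the $p$-adic valuation of a number, or of the Fitting ideal of a finite module.

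\begin{thm}[See Theorem \ref{bound}] \label{intro1}
Suppose $\Pi$ satisfies Assumption \ref{ass_def}, as it always does for $n\equiv 3 \bmod 4$. There is an integer $M\geq 1$ such that, for every inert $p$ satisfying Assumption \ref{ass_p} and every admissible $\xi$, the group $\Sel(\xi)$ is finite and
$$ v(\Sel(\xi))\leq v\left(M\cdot\frac{L(1,\Pi\otimes\xi)}{L(1,\Pi)}\right). $$
\end{thm}

\begin{thm}[See Theorem \ref{equivariant} and Corollary \ref{formula}] \label{intro2}
Suppose moreover that $p\nmid M$. Over every admissible $p$-extension of $E$, the equivariant $L$-value generates the Fitting ideal of the dual Selmer group. In particular, for every admissible $\xi$ of $p$-power order,
$$ v\left(\frac{L(1,\Pi\otimes\xi)}{L(1,\Pi)}\right)=v(\Sel(\xi))+\sum_{w\mid\mathrm{cond}(\xi)}v\big(H^0(E_w,V(\xi)/T(\xi))\big). $$
\end{thm}

Here $\Sel(\xi)$ is the Tate--Shafarevich group and the last terms are the Tamagawa factors at the conductor. So this is the formula of \cite{BK90}, with $L(1,\Pi)$ in the role of the period. We do not treat central values or twists ramified at $p$. When $p\mid M$, or when the order of $\xi$ is not a power of $p$, we have in general only the inequality.

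In \S2 we set up the Selmer complexes. In \S3 we lift $\Pi$ by the theta correspondence to a definite unitary group in $n+1$ variables, and deduce that the equivariant $L$-value $\theta$ is integral. In \S4 we compute periods of these lifts by the Ichino--Ikeda formula. In \S5 we use congruences between the lifts and other forms to show that $\theta$ divides the product of the Fitting ideal with an auxiliary central $L$-value. The first two quantities depend on the quotient $\alpha/\beta$ of two characters, whereas the third is a function of $\alpha$ times a function of $\beta$. In \S6 we patch tame extensions into a power series ring $\Lambda$, where this separation of variables removes the auxiliary value. The Euler factors of $\theta$ then turn the divisibility into a main conjecture.

\begin{thm}[See Theorem \ref{mc}]
The patched $L$-value and the patched Fitting ideal agree in $\Lambda$ up to a constant factor, and the latter is prime to $p$.
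\end{thm}

Finally, in \S7 we descend to finite level.

Congruences of theta lifts have long been used to bound Selmer groups from below. The method goes back to Hida and Tilouine \cite{HT93}, was proposed for unitary groups in \cite{HLS05}, and has been carried out in low rank in \cite{BDSP12,AK13,Zha18}. These are the closest precedents that we know. They rely on the non-vanishing of a lift modulo $p$, which we do not need. Exact formulae for adjoint motives of modular forms are in \cite{DFG04}, and vanishing theorems at central points in higher rank are in \cite{LTXZZ22}.

Several ideas are borrowed. The construction of Selmer classes is that of Ribet and Wiles, in the form of \cite{BC09}, with the condition at $p$ handled as in \cite{NT23}. Coprimality by separation of variables appears in \cite{SU14}. Tame towers are used by Kurihara \cite{Kur14} and Kriz--Nordentoft \cite{KN23}, and are patched by Sweeting \cite{Swe20}. Our choice of primes follows \cite{MR04}. The principle that Euler factor relations make a one-sided divisibility rigid is in the spirit of \cite{BBDS21,SK26}.

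\section{Galois representations and Selmer complexes}

\subsection{Conjugate self-dual representations}

Let $E$ be an imaginary quadratic field with quadratic character $\varepsilon$. Let $n\geq 3$ and $N=n+1$. Let $\Pi$ be a unitary cuspidal representation of $\GL_n(\A_E)$ with $\Pi^c\cong\Pi^\vee$ and archimedean parameter $\bigoplus_i(z/\bar z)^{a_i}$, where the $a_i$ are distinct non-zero integers. Our $L$-functions have no archimedean factors, and a superscript removes further Euler factors. By the theorem of Jacquet and Shalika, $L(1,\Pi\otimes\xi)\neq0$ for all unitary $\xi$.

Given $p$, we fix an isomorphism $\C\cong\overline{\Q}_p$ and suppress it from the notation. A twist of $\Pi$ is regular algebraic. Hence $\Pi$ is tempered, and there is a representation $V$ of $G_E$ with $V^c\cong V^\vee$ which matches $\Pi$ at every finite place \cite{Car12,Car14}. It is defined over a finite extension $K/\Q_p$ with integers $\cO$, uniformiser $\varpi$ and residue field $k$. We will enlarge $K$ finitely many times. Let $\bO$ be the ring of integers of its maximal unramified extension. Fix a stable lattice $T$, put $T'=T^\vee(1)$, and denote reduction modulo $\varpi$ by a bar.

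For $j=n,N$ fix a unitary Hecke character $\eta_j$ of $E$, unramified away from the discriminant, with $\eta_j|_{\A_\Q^\times}=\varepsilon^j$. Put $\eta=\eta_n$. We use the endoscopic classification for unitary groups \cite{Mok15,KMSW14,CZ21}, namely base change, and the multiplicity formula (with multiplicity one) for generic parameters.

\begin{ass} \label{ass_def}
There is a positive definite hermitian space $\mathscr V$ of dimension $N$, and an automorphic representation $\pi_0$ of $G=\mathrm U(\mathscr V)$, with base change $\eta\otimes(\Pi\boxplus 1)$. We fix such a pair.
\end{ass}

\begin{rmk}
The two summands define elements $e_\Pi,e_1$ of each local component group. By the multiplicity formula we need local characters whose product is trivial on both, the archimedean character being that of the compact form. This can be arranged if $\Pi$ is square integrable at a non-split finite place, where $e_\Pi$ and $e_1$ are independent.

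It can also be arranged whenever $4\mid N$. The archimedean character alternates in sign along the $N$ exponents, so it then takes the same value on $e_\Pi$ and $e_1$. If that value is $-1$, we correct it at an inert prime where $\Pi$ is unramified, at which $e_\Pi=e_1\neq1$ because $n$ is odd. In both cases $\pi_0$ can be taken unramified at any given inert prime where $\Pi$ is unramified.

In particular, take the base change to $\GL_3$ of a stable cohomological form on GU(2,1). Its twists by conjugate self-dual characters of type $(z/\bar z)^j$, $j\in\Z$, satisfy our conditions for all but three values of $j$. \lozengeend
\end{rmk}

\begin{ass} \label{ass_p}
We assume that $p$ satisfies the following:
\begin{itemize}
\item $p\geq n+3$, $p$ is inert in $E$, and $\pi_{0,p}$ has a vector fixed by a hyperspecial subgroup;
\item the restriction of $\bar T$ to $G_{E^{\mathrm{ab}}}$ is absolutely irreducible and not self-dual;
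\item for $i=0,1$ there is $g_i\in G_{E^{\mathrm{ab}}}$ whose characteristic polynomial on $\bar T$ vanishes to order exactly $i$ at $1$.
\end{itemize}
\end{ass}

The last two conditions are stable under twisting. They hold if the residual image contains $\mathrm{SL}_n(\F_p)$ or $\mathrm{SU}_n(\F_p)$, as these groups are perfect and contain suitable diagonal matrices.

\subsection{Local conditions}

Let $S$ be a finite set of primes containing those at which $E$ or $\Pi$ ramifies.

\begin{defn}
Let $Q$ be a finite set of split primes outside $S$. A finite quotient $\Gamma$ of $\A_E^\times/E^\times\A_\Q^\times$ is \emph{admissible of level $Q$} if it is unramified outside $Q$ and has trivial decomposition groups above $S$. Its characters are called admissible.
\end{defn}

An admissible group has trivial decomposition group at every non-split prime, and in particular at $p$. We may therefore add non-split primes to $S$ at will. Whenever Galois cohomology is involved we include $p$ in $S$. We view elements of group rings as functions of characters. If $\ell\notin S$ is split, and unramified in $\Gamma$, define $P_\ell\in\cO[\Gamma]$ by $P_\ell(\xi)=L_\ell(1,\Pi\otimes\xi)^{-1}$.

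Let $\Gamma$ be an admissible $p$-group of level $Q$. Put $R=\cO[\Gamma]$, $\mathbf T=T\otimes R$ and $\mathbf T'=\Hom_R(\mathbf T,R)(1)$. Consider the classes in $H^1(E,\mathbf T\otimes K/\cO)$ which lie in the image of $H^1_f(E_w,\mathbf T\otimes K)$ for all $w\nmid Q$. Let $X_{\Gamma,Q}$ be the Pontryagin dual of this group. Following \cite{Nek06}, let $C_{\Gamma,Q}$ be the mapping fibre of
$$ R\Gamma(G_{E,S\cup Q},\mathbf T')\oplus\bigoplus_{w\mid S}\big(H^1_f(E_w,T')\otimes R\big)[-1]\longrightarrow\bigoplus_{w\mid S\cup Q}R\Gamma(E_w,\mathbf T'). $$
This makes sense because $H^0(E_w,T')=0$ by temperedness. Omitting the terms with $w\mid Q$ gives a complex $C^{\mathrm{rel}}$ and a triangle
\begin{equation} \label{triangle}
\bigoplus_{w\mid Q}R\Gamma(E_w,\mathbf T')[-1]\longrightarrow C_{\Gamma,Q}\longrightarrow C^{\mathrm{rel}}.
\end{equation}
The submodule $H^1_f(E_w,T')$ is saturated, with $\varpi$-torsion $H^0(E_w,\bar T')$. Hence $H^0(C^{\mathrm{rel}}\otimes^{\mathbb L}k)=H^0(E,\bar T')=0$. Likewise $H^1(C^{\mathrm{rel}}\otimes^{\mathbb L}k)$ consists of the classes in $H^1(E,\bar T')$ lying in the image of $H^1_f(E_w,T')$ for all $w\nmid Q$.

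\begin{lem} \label{square}
\begin{enumerate}[i)]
\item $C_{\Gamma,Q}$ is represented by a square matrix over $R$, placed in degrees $1$ and $2$, with cokernel $X_{\Gamma,Q}$. Its determinant $x_{\Gamma,Q}$ generates $\Fitt_R(X_{\Gamma,Q})$ and is compatible, up to units, with passage to quotients of $\Gamma$.
\item If $\ell\in Q$ is unramified in $\Gamma$, then $x_{\Gamma,Q}=P_\ell\, x_{\Gamma,Q\smallsetminus\ell}$ up to a unit.
\end{enumerate}
\end{lem}
\begin{proof}
The complex is perfect and commutes with base change. By Poitou--Tate duality its $H^2$ is $X_{\Gamma,Q}$, and its $H^3$ is dual to $H^0(E,\mathbf T\otimes K/\cO)=0$. By \eqref{triangle} its reduction to $k$ has no cohomology in degrees $\leq0$. The Hodge--Tate weights of $T'$ at the two embeddings are the $1\pm a_i$, and exactly $n$ of these are positive. So $H^1_f(E_p,T')$ has rank $n$, and the Euler characteristic is $-n-n+2n=0$. This proves (i).

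For (ii), the fibre of $C_{\Gamma,Q}\to C_{\Gamma,Q\smallsetminus\ell}$ is the sum over $w\mid\ell$ of the complexes $[\mathbf T'\xrightarrow{1-\Fr_w}\mathbf T']$ in degrees $1$ and $2$. Its determinant is $P_\ell$, since $V^\vee\cong V^c$.
\end{proof}

\section{Equivariant $L$-values}

\subsection{Theta series at CM points}

For a number field $F$ and a finite set of primes $Z$, let $\cO_{F,Z}$ be the ring of $Z$-integers in the maximal extension of $F$ unramified outside $Z$. The next lemma is a form of Katz's integrality principle \cite{Kat76}. We may assume $\#S\geq2$.

\begin{lem} \label{cm}
Let $\phi_\infty$ be a polynomial on $\mathbb R^d$ times $\prod_j e^{2\pi i\tau_jx_j^2}$, where the $\tau_j\in E$ lie in the upper half plane. Let $\phi_S\in\mathcal S(\Q_S^d)$. There is a finitely generated subgroup $\mathcal M\subset\C$ such that, for all sufficiently large $F$,
$$ \sum_{x\in\Q^d}(\phi_\infty\otimes\phi_S\otimes\phi_Z\otimes\mathbf 1)(x)\in\mathcal M\cdot\cO_{F,Z} $$
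whenever $Z\cap S=\emptyset$, $\{2,3\}\subset S\cup Z$, and $\phi_Z\in\mathcal S(\Q_Z^d)$ has values in $\cO_{F,Z}$. Here $\mathbf 1$ is the characteristic function of the integral points at the remaining primes.
\end{lem}
\begin{proof}
By multilinearity we may suppose that $d=1$, that the polynomial is $x^{2j+e}$ with $e\in\{0,1\}$, and that the finite part $\phi_f$ is the characteristic function of a coset. Let $D$ be Dedekind's eta function and put
$$ t(z)=D(z)^{-1-2e}\sum_x\phi_f(x)x^ee^{2\pi ix^2z}. $$
This is a modular function with rational Fourier coefficients and no poles in the upper half plane. Its level divides $L=L_SL_Z$, where $L_Z$ is supported on $Z$, and $L_S$ is supported on $S$ and depends only on $\phi_S$. We take $L_S$ divisible by two coprime integers $\geq3$.

By Poisson summation, the translates of $t$ under $\mathrm{SL}_2(\Z)$ have the same shape. In them $\phi_S$ is replaced by one of finitely many $\overline\Q$-valued functions, and $\phi_Z$ by a function with values integral over $\Z[1/Z]$. So a fixed integer multiple of $t$ lies in $A_L[1/Z]$, where $A_L$ is the normalisation of the $j$-line over $\Z$ in the modular function field of level $L$.

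The ring $A_L[1/Z]$ is finite \'etale over $A_{L_S}[1/Z]$ \cite{KM85}. Singular moduli are integral, so evaluation at $\tau$ maps $A_{L_S}$ into some $\cO_F$, and hence $A_L[1/Z]$ into $\cO_{F,Z}$. Fix a derivation $\partial$ of $A_{L_S}$ which does not vanish at $\tau$. It extends to $A_L[1/Z]$. The required sum is a constant times the $j$-th derivative of $D^{1+2e}t$ at $\tau$, which is a fixed $\C$-linear combination of the values $(\partial^it)(\tau)$ for $i\leq j$.
\end{proof}

\subsection{Lifts to the definite group}

Let $H\subset G$ be the stabiliser of a non-zero vector. At each split prime $\ell$ we choose a place $\lambda\mid\ell$ and identify $(G,H)$ with $(\GL_N,\GL_n)$, integrally for almost all $\ell$. Put
$$ \kappa_j(\ell)=\prod_{i=1}^j(1-\ell^{-i}),\qquad \kappa_j=\prod_{\ell\in Q}\kappa_j(\ell). $$
Up to a power of $\ell$, $\kappa_j(\ell)$ is the index in $\GL_j(\Z_\ell)$ of any open pro-$\ell$ subgroup.

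We form theta lifts with the splitting characters $\eta_n,\eta_N$. The standard $L$-function of $\pi_0$ twisted by $\eta^{-1}$ is $L(s,\Pi)\zeta_E(s)$, and so has a pole at $s=1$. By the criterion of Kudla and Rallis, proved for unitary groups in \cite{Yam14}, such a pole implies that $\pi_0$ has a non-zero lift to $\mathrm U(\mathscr W)$ for some skew-hermitian space $\mathscr W$ of dimension $N-1$. This lift is cuspidal, since an earlier occurrence would make the unramified components of $\pi_0$ non-tempered. We obtain an irreducible cuspidal $\pi$ on $\mathrm U(\mathscr W)$ which lifts to $\pi_0$. At a split $\ell\notin S$, $\pi_\ell$ is an unramified unitary twist of $\Pi_\lambda$ \cite{Min08}.

At such an $\ell$ the Weil representation $\omega$ acts on $\mathcal S(M_{n\times N}(\Q_\ell))$, with $\omega(g,x)\phi(Y)$ equal to $\phi(g^{-1}Yx)$ times an unramified character. View an admissible $\xi$ as the character $z/\bar z\mapsto\xi(z)$ of $\mathrm U(1)$, and write $f_\xi=f\cdot(\xi\circ\det)$ for $f\in\pi$. Put
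$$ \Theta_\phi(f_\xi)(x)=\int_{[\mathrm U(\mathscr W)]}\Theta_\phi(g,x)\overline{f_\xi(g)}\,dg, $$
where $\Theta_\phi(g,x)$ is the theta kernel.

Add non-split primes to $S$ so that everything is unramified outside $S$. For factorisable data which are unramified outside $S\cup Q$, the Rallis inner product formula \cite{Ich07,GQT14} reads
\begin{equation} \label{rallis}
\|\Theta_\phi(f_\xi)\|^2=c\cdot L^Q(1,\Pi\otimes\xi)\prod_{\ell\in Q}\frac{1-\ell^{-1}}{\kappa_N(\ell)}\int_{\GL_n(\Q_\ell)}\langle\omega(g)\phi_\ell,\phi_\ell\rangle\overline{\langle gf_{\xi,\ell},f_{\xi,\ell}\rangle}\,dg.
\end{equation}
Here $f_{\xi,\ell}$ is a unit vector, and $\GL_n(\Z_\ell)$ and $M_{n\times N}(\Z_\ell)$ have volume $1$. The constant $c$ depends only on the data at $S$ and $\infty$, because $\xi$ is trivial there. It is non-zero if the local lifts of those data are non-zero.

\begin{prop} \label{lifts}
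Fix $f\in\pi$, spherical outside $S$, a function $\phi_S$, and a vector $\phi_\infty$ in the Fock model. After adding finitely many non-split primes to $S$, there are a number field $F$ and a finitely generated group $\mathcal M\subset\C$ with the following property.

Let $\Gamma$ be admissible of level $Q$. Let $\phi_Q$ take values in $\cO_{F,Q}[\Gamma]$ and satisfy $\omega(g)\phi_Q=[\det g]\phi_Q$ for $g\in\prod_{\ell\in Q}\GL_n(\Z_\ell)$. Let $p\geq 5$ be inert, and let $x\in G(\A_f)$ be trivial at $S\cup\{p\}$. Then $\xi\mapsto\Theta_{\phi(\xi)}(f_\xi)(x)$ is an element of $\C[\Gamma]$ with coefficients in $\mathcal M\cdot\cO_{F,Z}$, for some $Z$ not containing $p$.
\end{prop}
\begin{proof}
The automorphic forms $g\mapsto\xi(\det g)^{-1}\Theta_{\phi(\xi)}(g,x)$ have fixed level and fixed archimedean types. As $G(\mathbb R)$ is compact, they are killed by a fixed ideal of finite codimension in the centre of the enveloping algebra. They therefore lie in one finite-dimensional space. By real approximation, its dual is spanned by evaluations at finite adelic points. Hence there are fixed $c_j\in\C$ and $h_j\in\mathrm U(\mathscr W)(\A_f)$, trivial at almost all primes, with
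$$ \Theta_{\phi(\xi)}(f_\xi)(x)=\sum_jc_j\,\xi(\det h_j)^{-1}\Theta_{\phi(\xi)}(h_j,x). $$

Orthogonal bases split $\mathscr V\otimes\mathscr W$ into $nN$ symplectic planes with multiplication by $E$. This gives a global Schr\"odinger model in which the Fock vectors are as in Lemma \ref{cm}. At a prime $q$, the operators $\omega(g,x)$ and the changes of model are composed of substitutions, multiplications by additive characters, partial Fourier transforms, and scalars. The scalars are products of powers of $\sqrt q$, eighth roots of unity and values of the $\eta_j$. So for large $F$ these operators preserve $\cO_{F,Z}$-valued functions when $q\in Z$.

There are finitely many primes outside $S$ at which some $h_j$ is non-trivial or the unramified vector is not $\mathbf 1$. Add the non-split ones to $S$. Put the split ones in $Z$, together with $Q$, the primes where $x$ is not integral, and $\{2,3\}\smallsetminus S$. Now apply Lemma \ref{cm}.
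\end{proof}

\begin{thm} \label{theta}
There is an integer $M\geq1$ such that $\Omega=L(1,\Pi)/M$ has the following property. For every inert $p\geq5$, with $K$ large enough, and every admissible $\Gamma$ of level $Q$, the function
$$ \theta_{\Gamma,Q}(\xi)=L^Q(1,\Pi\otimes\xi)/\Omega $$
belongs to $\bO[\Gamma]$.
\end{thm}
\begin{proof}
Fix data at $S$ and $\infty$ with $c\neq0$. For $\ell\in Q$ choose $j\geq1$ with $\ell^j$ at least the conductor of $\Gamma$ at $\ell$. Write $Y=(A\mid b)$ with $b$ a column. Put $\phi_\ell(Y)=[\det A]^{-1}$ if $A\in\GL_n(\Z_\ell)$ and $b\equiv0\bmod\ell^j$, and $\phi_\ell(Y)=0$ otherwise.

The integrand in \eqref{rallis} is supported on $\GL_n(\Z_\ell)$, and the integral is $\ell^{-nj}\kappa_n(\ell)$. The lift $F_\xi$ transforms by a character under the subgroup $K_0\subset\GL_N(\Z_\ell)$ of matrices with last column congruent to ${}^t(0,\dots,0,*)$ modulo $\ell^j$. The index of $K_0$ is $\ell^{n(j-1)}(\ell^N-1)/(\ell-1)$, which is exactly the inverse of the factor at $\ell$ in \eqref{rallis}. Therefore
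$$ \prod_{\ell\in Q}[\GL_N(\Z_\ell):K_0]\cdot\|F_\xi\|^2=c\cdot L^Q(1,\Pi\otimes\xi). $$

Up to a fixed factor, the left side is a sum over a finite double coset space, weighted by the inverse orders of the stabilisers. These orders are bounded. By weak approximation the representatives $x$ can be taken trivial at $S\cup\{p\}$. Each term is a fixed hermitian form in the values at $x$ of the lifts attached to finitely many $G(\mathbb R)$-translates of $\phi_\infty$. By Proposition \ref{lifts}, the coefficients of $\xi\mapsto L^Q(1,\Pi\otimes\xi)/L(1,\Pi)$ lie in $\mathcal M'\cdot\cO_{F,Z}$, where $p\notin Z$ and both $F$ and the finitely generated group $\mathcal M'$ are fixed.

The ratios $L(1,\Pi\otimes\xi)/L(1,\Pi)$ are algebraic, by Harris's rationality theorem for $L$-values attached to theta lifts to definite groups \cite[\S4]{Har08}. Applying a $\overline\Q$-linear projection $\C\to\overline\Q$, we may thus assume $\mathcal M'\subset\overline\Q$. Let $M$ be a denominator for $\mathcal M'$.
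\end{proof}

The proof also shows that the lift $\pi_\xi$ of $\pi\otimes\xi$ is non-zero. It is irreducible by Howe duality \cite{GT16,Min08} and multiplicity one. Its base change is $\eta\otimes(\Pi\xi\boxplus1)$, and it agrees with $\pi_0$ at $S$, at $\infty$ and at all non-split primes. From now on $\Omega$ may be \emph{any} non-zero number for which all the $\theta_{\Gamma,Q}$ are integral. They satisfy the same relations as the $x_{\Gamma,Q}$ in Lemma \ref{square}.

\section{Periods of theta lifts}

\subsection{Howe vectors}

Fix a prime $\ell\neq p$ and an additive character $\mathbf e$ of $\Q_\ell$ with kernel $\ell^2\Z_\ell$. Inside $\GL_j(\Q_\ell)$ let $U_j$ be the upper unipotent subgroup, $\mathcal P_j$ the mirabolic subgroup, and $J_j=1+\ell M_j(\Z_\ell)$. The formula $\chi(g)=\mathbf e(\sum_i g_{i,i+1})$ defines a character of $U_j$ and a character of $J_j$.

In Whittaker integrals, each group carries the measure giving its intersection with $J_j$ volume $1$. The invariant norm on a unitary Whittaker model is $\|W\|^2=\int_{U_j\backslash\mathcal P_j}|W|^2$. Put $\mathbf d=\mathrm{diag}(\ell^{2j-2},\dots,\ell^2,1)$. In an unramified generic representation, let $W^\circ$ be the translate by $\mathbf d$ of the spherical vector, scaled so that $W^\circ(1)=1$. It is fixed by the lower triangular part of $J_j$.

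For tempered representations of $G$ and $H$ over a local field, put
$$ I(W,W')=\frac{1}{\|W\|^2\|W'\|^2}\int_H\langle hW,W\rangle\langle hW',W'\rangle\,dh. $$
In this integral $\GL_n(\Z_\ell)$ has volume $1$. We write $\doteq$ for equality up to a power of $\sqrt\ell$ which does not depend on the representations.

\begin{lem} \label{howe}
Let $\tau$ be an irreducible tempered representation of $\GL_j(\Q_\ell)$.
\begin{enumerate}[i)]
\item The $\chi$-eigenspace of $J_j\cap\mathcal P_j$ in $\tau$ is a line, spanned by a vector $W^\flat$ with $W^\flat(1)=\|W^\flat\|=1$.
\item If $\tau$ is unramified, then $W^\flat$ is a $\chi$-eigenvector for all of $J_j$. Moreover $\langle W^\circ,W^\flat\rangle=1$ and $\|W^\circ\|^2\doteq\kappa_j(\ell)L(1,\tau\times\tau^\vee)$.
\item If $j=N$ and $\sigma$ is an unramified tempered representation of $\GL_n(\Q_\ell)$, then $I(W^\flat_\tau,W^\circ_\sigma)\doteq\kappa_n(\ell)^{-2}L(1,\sigma\times\sigma^\vee)^{-1}$.
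\end{enumerate}
\end{lem}
\begin{proof}
Restriction to $\mathcal P_j$ is injective on the Whittaker model, and its image contains the functions with compact support modulo $U_j$ \cite{Ber84}. Suppose an eigenvector is non-zero at $\mathrm{diag}(h,1)$. Equivariance under the last column forces the last row of $h$ to be $(0,\dots,0,1)$ modulo $\ell$, so $h\in\mathcal P_{j-1}J_{j-1}$. By induction the restriction to $\mathcal P_j$ is supported on $U_j(J_j\cap\mathcal P_j)$. This gives (i).

An unramified $\tau$ is induced from the lower Borel subgroup $B^-$. As $\chi$ is trivial on $B^-\cap J_j$, there is a $\chi$-eigenvector of $J_j$ supported on $B^-J_j$. By (i) it is a multiple of $W^\flat$. The decomposition $J_j=(J_j\cap U_j)(J_j\cap B^-)$ gives $\langle W^\circ,W^\flat\rangle=1$. The norm of $W^\circ$ is the unramified computation of \cite{JS81}.

For (iii), take the opposite Whittaker model for $\sigma$. Then \cite[\S18.4]{SV17} gives
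$$ I(W,W')\doteq\kappa_n(\ell)^{-1}\|W\|^{-2}\|W'\|^{-2}\Big|\int_{U_n\backslash\GL_n}WW'\Big|^2, $$
where the constant can be read off from the unramified case. For our vectors the last integral is $1$, by the same decomposition of $J_n$.
\end{proof}

\subsection{The Ichino--Ikeda formula}

\begin{lem} \label{sigma}
Let $\xi$ be admissible. Let $r\neq r'$ be split primes outside $S$ at which $\xi$ is trivial. There is a tempered automorphic representation $\sigma$ of $H$ with cuspidal base change such that:
\begin{itemize}
\item $\int_{[H]}F\varphi\neq0$ for some $\varphi\in\sigma$ and some $F\in\pi_\xi$ which is spherical at $p$;
\item $\sigma$ is unramified at all split primes outside $S\cup\{r,r'\}$;
\item some element $\gamma_r$ of wild inertia at $r$ acts on the parameter of $\sigma_r$ by a scalar of order greater than $nN$.
\end{itemize}
\end{lem}
\begin{proof}
A sufficiently ramified twist of any supercuspidal representation of $\GL_n(\Q_r)$ has the last property, and so do its unramified twists. At a split prime, the restriction of $\pi_\xi$ to $\GL_n$ contains the compact induction of a generic character of $U_n$. Hence there is a non-zero $F\in\pi_\xi$ which lies in the chosen Bernstein component of $H(\Q_r)$, is spherical at $p$, and is fixed by $H(\Z_\ell)$ at every other split $\ell\notin S$.

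By strong approximation $G(\Q)H(\A)G(\Q_{r'})$ is dense in $G(\A)$. So some $G(\Q_{r'})$-translate of $F$ is non-zero on $H(\A)$. Let $\sigma$ be the contragredient of a constituent of this restriction. Its base change is supercuspidal at $r$, hence cuspidal. It is also cohomological, hence tempered.
\end{proof}

Until the end of \S5, fix such a $\sigma$, with base change $\Sigma$, and a factorisable $\varphi$. Add to $S$ the primes $p,r,r'$ and the non-split primes where $H$ or $\varphi$ is ramified. The pair $(\Gamma,Q)$ now runs over admissible $p$-groups and their levels. A family of elements of group rings is \emph{bounded} if a single power of $p$ takes all their coefficients into $\bO$. Constants never depend on $(\Gamma,Q)$, and $\doteq$ refers to all $\ell\in Q$.

For characters $\alpha,\beta$ of $\Gamma$ put $\pi_{\alpha,\beta}=\pi_{\alpha/\beta}\otimes(\beta\circ\det)$. Its base change is $\eta\otimes(\Pi\alpha\boxplus\beta)$. Its Rankin--Selberg value against $\sigma$ is
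\begin{equation} \label{separate}
\cL_Q(\alpha,\beta)=L^Q(\tfrac12,\Sigma\times\eta\Pi\alpha)\cdot L^Q(\tfrac12,\Sigma\otimes\eta\beta).
\end{equation}
Its adjoint $L$-function is the product of an Asai $L$-function of $\Pi$, of $L(s,\varepsilon)$ and of $L(s,\Pi\otimes\alpha/\beta)$. So for a constant $c\neq0$,
\begin{equation} \label{adjoint}
L^Q(1,\pi_{\alpha,\beta},\Ad)\doteq c\cdot\theta_{\Gamma,Q}(\alpha/\beta)\cdot e_Q\prod_{\ell\in Q}(\ell-1)^2,
\end{equation}
where $e_Q=\prod_{\ell\in Q}\det(1-\ell^{-1}\Fr_\lambda\mid\ad^0V)$.

Let $\mathscr P(F)$ be the integral over $[H]$ of $F$ against the translate of $\varphi$ by $\mathbf d$ at the primes of $Q$. Let $\pi'$ be any member of the global packet of $\pi_{\alpha,\beta}$, and let $F\in\pi'$ be factorisable and spherical outside $S'=S\cup Q$. The Ichino--Ikeda formula, proved in the endoscopic case in \cite{BPCZ22}, states that $|\mathscr P(F)|^2/\|F\|^2$ is a non-zero constant times
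$$ \frac{L^{S'}(\frac12,\pi'\times\sigma)\prod_{i=1}^NL^{S'}(i,\varepsilon^i)}{L^{S'}(1,\pi',\Ad)\,L^{S'}(1,\sigma,\Ad)}\prod_{q\in S'\cup\{\infty\}}I_q, $$
where $I_q$ is the local integral $I$ of the two vectors. Suppose that $F_\ell=W^\flat$ for all $\ell\in Q$. Then Lemma \ref{howe}(iii) gives
\begin{equation} \label{II}
\frac{\kappa_n^2\,|\mathscr P(F)|^2}{\kappa_N\|F\|^2}\doteq c(F)\frac{\cL_Q(\alpha,\beta)}{L^Q(1,\pi_{\alpha,\beta},\Ad)}.
\end{equation}
Here $c(F)$ is a fixed non-zero multiple of $\prod_{q\in S\cup\{\infty\}}I_q\geq0$, and depends only on the components of $F$ at $S$ and $\infty$. By Lemma \ref{sigma}, $c(F)\neq0$ for some components in $\pi_0$ which are spherical at $p$. The same lemma gives $\cL_Q(\xi,1)\neq0$ for the character $\xi$ used to choose $\sigma$.

\begin{prop} \label{central}
The functions $\cL_Q$, viewed in the group rings of $\Gamma^2$, are bounded.
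\end{prop}
\begin{proof}
Choose theta data at $S$ and $\infty$ whose lifts have $c(F)\neq0$. For $\ell\in Q$ put $\phi_\ell(Y)=\mathbf e(\sum_i Y_{i,i+1})$ if $Y\equiv(1_n\mid0)\bmod\ell$, and $\phi_\ell(Y)=0$ otherwise. Let $F_\xi=\kappa_n\Theta_\phi(\mathbf df_\xi)$. The group $J_N\cap\mathcal P_N$ acts on $\phi_\ell$ by $\chi$, so $F_\xi$ has component $W^\flat$ at $\ell$.

The group $J_n$ acts on $\phi_\ell$ by $\chi^{-1}$, and every other element of $\GL_n(\Q_\ell)$ moves its support off itself. Also $\xi\circ\det$ is trivial on $J_n$. So the local integral in \eqref{rallis} is $\|\phi_\ell\|^2\mathrm{vol}(J_n)$ times the squared norm of the projection of $W^\circ/\|W^\circ\|$ onto $W^\flat$. By Lemma \ref{howe}(ii), applied with $\chi^{-1}$, this is $\doteq\kappa_n(\ell)^{-2}L(1,\Pi_\lambda\times\Pi_\lambda^\vee)^{-1}$. Comparing with \eqref{adjoint} gives
$$ \kappa_N\|F_\xi\|^2\doteq c'L^Q(1,\pi_\xi,\Ad),\qquad c'\neq0. $$
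Now \eqref{II} shows that $\cL_Q(\alpha,\beta)\doteq c''|\kappa_n\mathscr P(F_{\alpha/\beta}\cdot\beta\circ\det)|^2$.

It remains to bound this period and its complex conjugate. Up to a power of each $\ell$, $F_\xi$ is the lift of $f_\xi$ by $\sum_g\xi(\det g)^{-1}\omega(g\mathbf d^{-1})\phi_\ell$, where $g$ runs over $\GL_n(\Z_\ell)$ modulo an open pro-$\ell$ subgroup. So Proposition \ref{lifts} applies to it.

The functional $\kappa_n\mathscr P$ is a finite sum, with bounded weights, over points of $H(\A_f)$ trivial at $S$. At these points the finitely many archimedean components of $\varphi$ and $\bar\varphi$ are $p$-adically bounded. Indeed, they arise from finitely many vectors by applying an algebraic representation to elements of $H(\Q)$ lying in a compact subset of $H(\Q_p)$. The proposition follows.
\end{proof}

\section{Congruences}

\subsection{The Hecke algebra}

Fix components at $S$ and $\infty$, spherical at $p$, with $c(F)\neq0$. Choose a level subgroup of $G(\A_f)$ as follows. At $S$ it is independent of $(\Gamma,Q)$, fixes these components, and is hyperspecial at $p$. Outside $S\cup Q$ it is hyperspecial. At each $\ell\in Q$ it is a principal congruence subgroup of level at least $\ell^2$ which fixes the vectors $W^\flat$ of all the $\pi_{\alpha,\beta}$.

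Let $\mathcal A$ be the finite-dimensional space of forms of this level with the chosen archimedean component. It is a space of algebraic modular forms. A fixed lattice in the weight, stable under the level at $p$, defines a lattice $\mathcal A_\cO\subset\mathcal A$.

Each Hecke eigensystem in $\mathcal A$ has a semisimple $N$-dimensional Galois representation $\rho$. We normalise it by a fixed twist, so that $\pi_{\alpha,\beta}$ gives $V(\alpha)\oplus\beta$. Then $\rho^c\cong\rho^\vee$, and $\rho$ is unramified outside $S\cup Q$ and crystalline at $p$ with fixed weights. Let $\TT$ be the local factor, belonging to $\bar T\oplus k$, of the algebra generated by the Hecke operators at split primes outside $S\cup Q$. It is reduced, finite flat over $\cO$, and generated by the traces of the $\rho$. The family $\pi_{\alpha,\beta}$ defines a homomorphism
$$ \Phi:\TT\longrightarrow R_2=\cO[\Gamma^2]. $$

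Call a finite $G_{E_p}$-module \emph{torsion crystalline} if it is a subquotient of a lattice in a crystalline representation with weights in a fixed large interval. Let $L$ be such a lattice. Call a class in $H^1(E_p,L\otimes K/\cO)$ torsion crystalline if, for large $j$, the extension of $\cO/p^j$ by $p^{-j}L/L$ that it defines is torsion crystalline.

\begin{lem} \label{liu}
The torsion crystalline classes form an $\cO$-module which is finite modulo the image of $H^1_f(E_p,L\otimes K)$.
\end{lem}
\begin{proof}
They form a submodule, because the condition is stable under direct sums and subquotients. This submodule is cofinitely generated. Its divisible part therefore has finite index, and is the image of a subspace of $H^1(E_p,L\otimes K)$. An integral class in that subspace gives a lattice whose reductions modulo all $p^j$ are torsion crystalline. Such a lattice is crystalline by Liu's theorem \cite{Liu07}.
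\end{proof}

\begin{prop} \label{operator}
The map $\Phi$ is surjective. There are a constant $b$ and an element $t\in\TT$ such that $t\cdot\ker\Phi=0$ and
$$ \Phi(t)=p^b\cdot x_{\Gamma,Q}(\alpha/\beta)\cdot e_Q\cdot|\Gamma|^{-2}\prod_{\ell\in Q}(\ell-1)^2. $$
\end{prop}
\begin{proof}
Let $\mathcal R$ be the image of $\TT[G_E]$ in the product of the algebras $\mathrm{End}(\rho)$. As a $G_{E_p}$-module it is a lattice in a crystalline representation. By \cite[Theorem 1.4.4, Proposition 1.5.1]{BC09}, $\mathcal R$ is a generalised matrix algebra of type $(n,1)$. Its off-diagonal entries lie in finite $\TT$-modules $B,B'$, and $I=BB'$ is the reducibility ideal. Thus $\Phi(I)=0$.

Over $A=\TT/I$ the diagonal blocks give conjugate self-dual deformations $\rho_1$ of $\bar T$ and $\tilde\beta$ of the trivial character. As $p\nmid n$, we may write $\rho_1=\rho^0\otimes\tilde\alpha$ with $\det\rho^0=\det T$ and $\tilde\alpha$ residually trivial. The decomposition of a reducible pseudocharacter is unique in this situation. So $\Phi$ sends $\tr\rho^0$ to $\tr\,T$, and sends $\tilde\alpha,\tilde\beta$ to the two tautological characters. In particular $\Phi$ is surjective. We construct $t$ as a product of three factors.

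\emph{Extensions.} Let $f:B\to R_2\otimes K/\cO$ be $\TT$-linear. Applying $f$ to the upper right block and dividing by $\beta$ gives a cocycle with values in $T\otimes R_2(\alpha/\beta)\otimes K/\cO$. The resulting map to $H^1(G_{E,S\cup Q},-)$ is injective, since a splitting of the extension commutes with the two idempotents of $\mathcal R$ and so forces $f=0$ (compare \cite[Theorem 1.5.5]{BC09}).

At finite level the extension is an $\mathcal R$-module, so it is torsion crystalline. Since $\Gamma$ is locally trivial above $S$, the local cohomology there is $H^1(E_w,V/T)\otimes R_2$. Above $p$, every coordinate of our class is torsion crystalline. At the other places above $S$, the image of $H^1_f(E_w,V)$ has finite index in $H^1(E_w,V/T)$, because $H^0(E_w,T')=0$.

By Lemma \ref{liu} and duality, $B\otimes_\TT R_2$ is a quotient of a module $X'$ in an exact sequence
$$ Y\otimes R_2\longrightarrow X'\longrightarrow X_{\Gamma,Q}\otimes_RR_2\longrightarrow0, $$
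where $Y$ is a fixed finite module. Fitting ideals commute with base change. So some $t_1\in\Fitt_\TT(B)$ has $\Phi(t_1)=p^{b_1}x_{\Gamma,Q}(\alpha/\beta)$, with $b_1$ constant. It kills $B$, and hence $I$.

\emph{Deformations.} Let $A_0\subset A$ be the $\cO$-algebra generated by the values of $\tr\rho^0$, and by the values of $\tilde\alpha,\tilde\beta$ on the inertia groups above $S$. Then $\Phi(A_0)=\cO$. Let $\mathfrak j$ be the kernel of $\Phi|_{A_0}$. By Carayol's lemma $\rho^0$ is defined over $A_0$. Since $E_p^\times=\Q_p^\times\cO_{E_p}^\times$, so are the restrictions of $\rho_1$ and $\tilde\beta$ to $G_{E_p}$. Their finite quotients are torsion crystalline.

An element of $\Hom(\mathfrak j/\mathfrak j^2,K/\cO)$ is determined by the first order deformations it induces of $\rho^0$ and of the two characters on inertia above $S$. For the characters there are boundedly many possibilities, by local class field theory away from $p$ and by Lemma \ref{liu} at $p$.

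The deformation of $\rho^0$ is conjugate self-dual. It is therefore a class in $H^1(G_{\Q,S\cup Q},\ad^0T\otimes K/\cO)$, for the usual extension of the adjoint action to $G_\Q$, and it is torsion crystalline at $p$. Thorne's theorem \cite{Tho22} states that $H^1_f(\Q,\ad V)=0$ if $V$ is absolutely irreducible over $E(\mu_{p^\infty})$, as it is here. With Lemma \ref{liu} and temperedness, it shows that the classes in question which are unramified at $Q$ lie in a fixed finite group.

Ramification at $Q$ is measured by $\bigoplus_{\ell\in Q}H^0(\Q_\ell,\ad^0T(-1)\otimes K/\cO)$, whose Fitting ideal is generated by $e_Q$. So $p^{b_2}e_Q\in\Fitt_\cO(\mathfrak j/\mathfrak j^2)$ for a constant $b_2$. Lift this element to $t_2\in\Fitt_{A_0}(\mathfrak j)$. Then $t_2\mathfrak j=0$.

\emph{Twists.} Let $\Gamma_Q$ be the maximal $p$-quotient of the ring class group of conductor $\prod_{\ell\in Q}\ell$. Modulo $\mathfrak jA$, the characters $\tilde\alpha,\tilde\beta$ factor through $\Gamma_Q$, and their values generate $A/\mathfrak jA$. So $A/\mathfrak jA$ is a quotient of $\cO[\Gamma_Q^2]$. Let $t_3\in A$ lift the norm element of $\ker(\Gamma_Q^2\to\Gamma^2)$. It multiplies $\ker\Phi/I$ into $\mathfrak jA$, and $\Phi(t_3)=|\Gamma_Q|^2/|\Gamma|^2$.

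Lift $t_2,t_3$ to $\TT$. Then $t_1t_2t_3$ kills $\ker\Phi$. As $|\Gamma_Q|$ divides $\#\mathrm{Cl}(E)\prod(\ell-1)$, a suitable multiple of this product is the required $t$.
\end{proof}

\subsection{A divisibility at finite level}

\begin{thm} \label{divides}
There is a constant $b$ such that $\theta_{\Gamma,Q}(\alpha/\beta)$ divides $p^b\,x_{\Gamma,Q}(\alpha/\beta)\,\cL_Q(\alpha,\beta)$ in $\bO[\Gamma^2]$, for all $(\Gamma,Q)$.
\end{thm}
\begin{proof}
Define $\delta\in\mathcal A$ by $\langle F,\delta\rangle=\mathscr P(F)$. As in Proposition \ref{central}, $\kappa_n\mathscr P$ is a sum of evaluations with bounded coefficients, so it is bounded on $\mathcal A_\cO$. Similarly $\kappa_N\langle\ ,\ \rangle$ is a sum over double cosets of one fixed non-degenerate pairing, with weights whose valuations are bounded above and below. Hence $\kappa_n\kappa_N^{-1}\delta$ has bounded denominator with respect to $\mathcal A_\cO$.

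Let $e$ be the projector onto the $\chi$-eigenspace of $\prod_{\ell\in Q}(J_N\cap\mathcal P_N)$. This group has pro-order prime to $p$, so $e$ preserves $\mathcal A_\cO\otimes\bO$. Therefore the numbers $\kappa_n^2\kappa_N^{-1}\mathscr P(e\,s\,t\,\delta)$ are bounded, where $s\in\TT$ is arbitrary and $t$ is as in Proposition \ref{operator}.

The operator $t$ kills every eigensystem other than those of the $\pi_{\alpha,\beta}$. Let $\delta_{\alpha,\beta}$ be the component of $\delta$ in the corresponding eigenspace $\mathcal A_{\alpha,\beta}$. Then $\mathscr P(e\delta_{\alpha,\beta})=\sum|\mathscr P(F)|^2$, where $F$ runs over an orthonormal basis of $e\mathcal A_{\alpha,\beta}$. By Lemma \ref{howe}(i) and the multiplicity formula, such a basis is indexed by a finite set of components at $S$ which is independent of $\alpha$, $\beta$ and $Q$. So \eqref{II} gives, with a constant $c\neq0$,
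$$ \kappa_n^2\kappa_N^{-1}\mathscr P(e\,s\,t\,\delta)\doteq c\sum_{\alpha,\beta}\Phi(s)(\alpha,\beta)\,\Phi(t)(\alpha,\beta)\frac{\cL_Q(\alpha,\beta)}{L^Q(1,\pi_{\alpha,\beta},\Ad)}. $$
Let $\Phi(s)$ run over the elements of $\Gamma^2$. By Fourier inversion, the function $|\Gamma|^2\Phi(t)\cL_Q/L^Q(1,\pi_{\alpha,\beta},\Ad)$ is bounded. Now substitute \eqref{adjoint} and the formula for $\Phi(t)$.
\end{proof}

\section{A horizontal main conjecture}

\subsection{Auxiliary primes}

Fix an admissible $p$-group $\Delta$ of level $Q_0$, possibly trivial, whose characters take values in $\cO$. For each character $\xi$ of $\Delta$ choose $\sigma_\xi$ by Lemma \ref{sigma}. We use different primes $r,r'$ for different $\xi$, all lying outside $Q_0$ and with trivial decomposition groups in $\Delta$. Enlarge $S$ accordingly. This changes neither the $\theta_{\Gamma,Q}$ nor the $X_{\Gamma,Q}$. Write $\cL^\xi_Q$ for the function \eqref{separate} formed with $\sigma_\xi$.

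Given a set $Q$ and classes $\psi_\ell\in H^1(\Q_\ell,\F_p)$ for $\ell\in Q$, define a Selmer group $\mathcal S(\psi)\subset H^1(E,\bar T')$. The local condition at $w\mid\ell\in Q$ is $\psi_\ell\cup H^0(E_w,\bar T')$. At every other place it is the image of $H^1_f(E_w,T')$.

\begin{lem} \label{primes}
For each $m\geq1$ there is a set $Q_m=Q^1\sqcup Q^2\sqcup Q^3$, of bounded size and disjoint from $Q_0$, and an admissible group $\Gamma_m\cong(\Z/p^m)^{Q_m}$ of level $Q_m$ which is the product of its inertia groups, such that:
\begin{enumerate}[i)]
\item each $\ell\in Q_m$ is $1$ modulo $p$, and $1$ is an eigenvalue of $\Fr_\lambda$ on $\bar T$ with multiplicity one for $\ell\in Q^1\cup Q^2$ and multiplicity zero for $\ell\in Q^3$;
\item the Euler factors at $Q_m$ of each $\cL^\xi_{Q_0}(\xi,1)$ are $p$-adic units;
\item the inertia generators and Frobenius elements at the places $\lambda$ above $Q^1\cup Q^2$, together with the Frobenius elements at the places $\lambda$ above $Q_0$, are independent in $\Gamma_m/p$;
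\item for $i=1,2$ there is $\psi\in\Hom(\Gamma_m,\F_p)$, unramified at $Q^i$ and locally non-zero at every prime of $Q^1\cup Q^2$, with $\mathcal S(\psi)=0$.
\end{enumerate}
\end{lem}
\begin{proof}
Choose a finite set $S_1\supset S$, disjoint from $Q_0$, whose places generate the class group. Let $E_m$ be obtained from $E(\mu_{p^m})$ by adjoining the $p^m$-th roots of the $S_1$-units. Suppose that $\ell\notin S_1$ splits completely in $E_m$. Then a discrete logarithm of $z_\lambda/\overline{z_{\bar\lambda}}$ modulo $p^m$ kills the $S_1$-units. It thus defines an admissible character of order $p^m$, totally ramified at $\ell$ and unramified elsewhere. The group $\Gamma_m$ will be cut out by these characters.

Replacing $g_0,g_1$ by $p$-power powers, we may assume that they fix $E_m$. Put $L=E_m(\bar T)$. By Chebotarev we will choose places $\lambda$ of degree one with Frobenius $g$ in $G_Lg_1$ or in $G_Lg_0$. This gives (i).

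Apart from (ii), every further condition on $g$ will concern a Galois $p$-extension of $E(\bar T,\mu_p)$. The wild elements $\gamma_r$ act trivially on such fields. The Euler factor of $\cL^\xi_{Q_0}(\xi,1)$ at $\lambda$ is $\det(1-g)$ on a representation of dimension $nN$. The element $\gamma_r$ belonging to $\xi$ acts on this representation by a scalar whose order is prime to $p$ and exceeds $nN$, and the other $\gamma_r$ act trivially. After multiplying $g$ by powers of the $\gamma_r$, all these determinants are therefore units. The eigenvalues at $\bar\lambda$ are inverse to those at $\lambda$ modulo $\varpi$. So (ii) can always be arranged.

We now construct $Q^1$ and classes $\psi_\ell\neq0$ with $\mathcal S(\psi)=0$, one prime at a time. At each stage $\mathcal S(\psi)$ has the same dimension as its dual Selmer group in $H^1(E,\bar T)$. This holds at the start by Lemma \ref{square}. It persists by the Greenberg--Wiles formula, since we only replace lines by lines. Suppose that both groups are non-zero, and pick non-zero classes $z$ and $z^*$ in them.

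Let $\ell$ be a new prime with Frobenius $g\in G_Lg_1$. Put $\mathcal H=H^1(\Q_\ell,k)$ and $Y=\bigoplus_{w\mid\ell}H^0(E_w,\bar T')$, both of dimension $2$. The local $H^1$ above $\ell$ is $\mathcal H\otimes Y$ for $\bar T'$ and $\mathcal H\otimes Y^*$ for $\bar T$, and the cup product on $\mathcal H$ is symplectic. Let $\psi_0$ be a non-zero unramified $\F_p$-valued class. The localisations of $z,z^*$ have the form $\psi_0\otimes y$ and $\psi_0\otimes y^*$.

We claim that $g$ can be chosen with $\langle y,y^*\rangle\neq0$. The classes $z,z^*$ and their complex conjugates take values in $\bar T^\vee(1)$, $\bar T$, $\bar T(1)$ and $\bar T^\vee$. These modules are absolutely irreducible and pairwise non-isomorphic, by Assumption \ref{ass_p}.

Each of them has trivial $H^1$ for $\mathrm{Gal}(L/E)$. For the quotient $\mathrm{Gal}(E(\bar T,\mu_p)/E)$ this follows from Guralnick's theorem \cite{Gur99} that a finite linear group in dimension at most $p-2$ with no non-trivial normal $p$-subgroup acts semisimply. The kernel of this quotient has a $G_E$-stable filtration with steps of order $p$, so it has no non-zero equivariant map to any of the four modules.

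It follows that the image of $G_L$ under the four cocycles is an additive group which spans the direct sum over $k$. For $g=hg_1$, the number $\langle y,y^*\rangle$ is a quadratic polynomial in the image of $h$. Its quadratic part is a sum of two non-zero pairings between eigenlines of $g_1$, in separate variables. As $p$ is odd, such a polynomial cannot vanish on a spanning additive group. This proves the claim.

Let $\mathcal G\subset\mathcal H\otimes Y$ be the image of the Selmer group relaxed at $\ell$. Imposing $\psi_\ell$ changes the dimension of the Selmer group by
$$ \dim\mathcal G\cap(\psi_\ell\otimes Y)-\dim\mathcal G\cap(\psi_0\otimes Y). $$
The second term is $1$ or $2$. Let $y'$ span the annihilator of $y^*$, so that $y'$ is independent of $y$. For ramified $\psi_\ell$, global reciprocity against $z^*$ shows that the first intersection lies in the line spanned by $\psi_\ell\otimes y'$. If the second term is $2$, the dimension drops. If it is $1$, then $\psi_0\otimes y'\notin\mathcal G$, so the first term vanishes for one of $\psi_\ell$ and $\psi_\ell+\psi_0$. Again the dimension drops.

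This produces $Q^1$ in boundedly many steps. Starting afresh, we produce a disjoint set $Q^2$ in the same way.

Finally, for each $\ell_0\in Q_0\cup Q^1\cup Q^2$ choose $a\in E^\times$ generating $\lambda_0$ away from $S_1$. The character attached to a new prime $\ell$ is non-zero modulo $p$ on $\Fr_{\lambda_0}$ exactly when $a/\bar a$ is not a $p$-th power at $\lambda$. The corresponding Kummer extensions of $L$ are independent, by their ramification. So for each $\ell_0$ we can choose a prime with Frobenius in $G_Lg_0$ whose character detects $\Fr_{\lambda_0}$ and none of the other Frobenius elements. These primes form $Q^3$, and (iii) follows.

By (iii), any classes $\psi_\ell$ at $Q^1\cup Q^2$ come from a character of $\Gamma_m$. Take the classes constructed above on one of the two sets, and $\psi_0$ on the other. The class $\psi_0$ imposes the unramified condition, and the local cohomology at $Q^3$ is zero. This gives (iv).
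\end{proof}

\subsection{The main conjecture}

Fix a non-principal ultrafilter on the integers $m$. We may assume that the sizes of the $Q^i$ are constant, and we number their elements. Put $\nu=\#(Q^1\cup Q^2)$. Choose a basis of $\Gamma_m$ beginning with the elements in Lemma \ref{primes}(iii). Subtracting $1$ from the basis elements gives variables for $\bO[\Gamma_m]$. For $\ell\in Q^1\cup Q^2$, let $s_\ell$ be the variable attached to inertia and $u_\ell$ the one attached to Frobenius.

Modulo any fixed power of its maximal ideal, $\bO[\Gamma_m]$ is independent of large $m$. Taking ultraproducts and then the inverse limit gives a ring homomorphism
$$ \prod_m\bO[\Gamma_m]\longrightarrow\Lambda=\widehat\cO[[s_\ell,u_\ell,\dots]]. $$
Here $\widehat\cO$ is a complete discrete valuation ring over $\bO$ with uniformiser $\varpi$, and there are finitely many variables. The same construction applies to $\Gamma_m^2$ and to $\Delta\times\Gamma_m$. Let $\theta_\infty,x_\infty\in\Lambda$ be the limits of $\theta_{\Gamma_m,Q_m}$ and $x_{\Gamma_m,Q_m}$. Let $\theta^\Delta_\infty,x^\Delta_\infty\in\Lambda[\Delta]$ be the limits of the elements attached to $(\Delta\times\Gamma_m,Q_0\cup Q_m)$.

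We record how the Euler factors behave modulo $\varpi$ and the augmentation ideal of $\Delta$. By Lemma \ref{primes}, $P_\ell$ is a unit for $\ell\in Q^3$ and is non-zero for $\ell\in Q_0$. For $\ell\in Q^1\cup Q^2$ it is defined modulo $s_\ell$, and equals $u_\ell^2$ times a unit.

\begin{prop} \label{onesided}
For each character $\xi$ of $\Delta$, $\theta^\Delta_\infty(\xi)$ divides $x^\Delta_\infty(\xi)$ in $\Lambda[1/p]$. Also $\theta_\infty$ divides $x_\infty$ in $\Lambda[1/p]$.
\end{prop}
\begin{proof}
By Proposition \ref{central}, a fixed multiple of $\cL^\xi_{Q_0\cup Q_m}(\xi\alpha,\beta)$ has a limit $\cL(\alpha,\beta)\in\Lambda\widehat\otimes\Lambda$. By Lemma \ref{primes}(ii), $\cL(1,1)\neq0$. By \eqref{separate},
$$ \cL(\alpha,\beta)\cL(1,1)=\cL(\alpha,1)\cL(1,\beta). $$
So Theorem \ref{divides} shows that, after inverting $p$, $\theta^\Delta_\infty(\xi)(\alpha/\beta)$ divides $x^\Delta_\infty(\xi)(\alpha/\beta)\,\cL(\alpha,1)\,\cL(1,\beta)$.

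Let $f\in\Lambda$ be a prime element not dividing $p$. In the coordinates $(\alpha/\beta,\alpha)$, the quotient of $\Lambda\widehat\otimes\Lambda$ by $f(\alpha/\beta)$ is a power series ring over the domain $\Lambda/f$, which contains $\widehat\cO$. Thus $f(\alpha/\beta)$ is prime and does not divide $\cL(\alpha,1)$. Likewise it does not divide $\cL(1,\beta)$. The first claim follows by unique factorisation. For the second, take $\xi=1$ and cancel the Euler factors at $Q_0$.
\end{proof}

\begin{lem} \label{leading}
The reduction $\bar x_\infty$ is non-zero. Its lowest homogeneous part $x^*$ involves only the variables $s_\ell,u_\ell$, and is homogeneous of degree $2$ in each pair. For $i=1,2$ it remains non-zero after setting $s_\ell=0$ for all $\ell\in Q^i$.
\end{lem}
\begin{proof}
We work with $C=C_{\Gamma_m,Q_m}$ for large $m$. Let $\ell\in Q^1\cup Q^2$ and $R'=k[\Gamma_m]/(s_\ell,u_\ell)$. By \eqref{triangle}, $H^1(C\otimes^{\mathbb L}R')$ contains $\bigoplus_{w\mid\ell}H^0(E_w,\bar T')\otimes R'$, which is free of rank $2$. The group algebra $R'$ is self-injective, so this submodule is a direct summand of the degree $1$ term. In a suitable basis, two columns of the matrix representing $C$ therefore vanish in $R'$. Hence its determinant lies in $(s_\ell,u_\ell)^2$ modulo $\varpi$, and in the limit
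$$ \bar x_\infty\in\bigcap_\ell(s_\ell,u_\ell)^2=\prod_\ell(s_\ell,u_\ell)^2. $$

It remains to show that the part of degree $2\nu$, viewed as a polynomial on $\Hom(\Gamma_m,\F_p)$, is non-zero at the two characters $\psi$ of Lemma \ref{primes}(iv). Since $\mathcal S(\psi)=0$, the triangle \eqref{triangle} gives
$$ H^1(C\otimes^{\mathbb L}k)=\bigoplus_{w\mid Q_m}H^0(E_w,\bar T'), $$
which has dimension $2\nu$. Lift $\psi$ to a map $\Gamma_m\to\Z/p^m$, and base change $C$ to $k[\Z/p^m]=k[y]/y^{p^m}$. Up to sign, the Bockstein map $H^1(C\otimes^{\mathbb L}k)\to H^2(C\otimes^{\mathbb L}k)$ sends $(a_w)$ to the image of $(\psi\cup a_w)\in\bigoplus H^1(E_w,\bar T')$. That image vanishes only if $(\psi\cup a_w)$ comes from a class in $\mathcal S(\psi)$. So the Bockstein map is injective. The determinant over $k[y]/y^{p^m}$ is therefore $y^{2\nu}$ times a unit, as required.
\end{proof}

\begin{thm} \label{mc}
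There is an integer $\mu\geq0$ such that $\theta_\infty\Lambda=\varpi^\mu x_\infty\Lambda$, and $x_\infty$ is not divisible by $\varpi$. Moreover $\Sel(1)$ is finite, and
$$ v(\Sel(1))=v\big(L(1,\Pi)/\Omega\big)-v(\varpi^\mu). $$
\end{thm}
\begin{proof}
By Proposition \ref{onesided} and Lemma \ref{leading} we can write $\theta_\infty=\varpi^\mu\theta'$, where $\theta'$ is prime to $\varpi$ and divides $x_\infty$ in $\Lambda$. Let $\theta^*$ be the lowest homogeneous part of $\bar\theta'$. It divides $x^*$. So it involves only the variables $s_\ell,u_\ell$, and is homogeneous of some degree $d_\ell\leq2$ in each pair.

Fix $i\in\{1,2\}$ and set $s_\ell=0$ for $\ell\in Q^i$. Then $\theta_\infty$ becomes divisible by $\prod_{\ell\in Q^i}P_\ell$. This product is prime to $\varpi$, so it also divides the specialisation of $\theta'$. The specialisation of $\theta^*$ is non-zero by Lemma \ref{leading}, and is therefore divisible by $\prod_{\ell\in Q^i}u_\ell^2$. Hence $d_\ell=2$ for $\ell\in Q^i$.

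This holds for both values of $i$. So $\bar\theta'$ and $\bar x_\infty$ vanish to the same order at the origin, and $x_\infty/\theta'$ is a unit.

Now set $s_\ell=0$ for all $\ell\in Q^1\cup Q^2$. By Lemma \ref{square}(ii), the non-zero Euler factors at these primes can be cancelled from both sides. Then set the remaining variables to zero. The Euler factors at $Q^3$ are units, so $L(1,\Pi)/\Omega$ and $\varpi^\mu x_{1,\emptyset}$ differ by a unit. Finally, $x_{1,\emptyset}$ generates the Fitting ideal of the dual of $\Sel(1)$.
\end{proof}

\section{The order of the Bloch--Kato Selmer group}

We return to the original set $S$, and to the period $\Omega=L(1,\Pi)/M$ of Theorem \ref{theta}. Assumptions \ref{ass_def} and \ref{ass_p} remain in force.

\begin{thm} \label{bound}
For every admissible character $\xi$, the group $\Sel(\xi)$ is finite and
$$ v(\Sel(\xi))\leq v\big(L(1,\Pi\otimes\xi)/\Omega\big). $$
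\end{thm}
\begin{proof}
Let $Q'$ be the set of primes at which $\xi$ ramifies. The representation $\Pi\otimes\xi$ satisfies both assumptions, with $\pi_\xi$ in place of $\pi_0$ and $S\cup Q'$ in place of $S$. Its local $L$-factors at $Q'$ are $1$. So Theorem \ref{theta} at level $Q\cup Q'$ shows that its equivariant $L$-values are integral for the same $\Omega$. Apply Theorem \ref{mc} to $\Pi\otimes\xi$.
\end{proof}

\begin{thm} \label{equivariant}
Suppose that equality holds in Theorem \ref{bound} for $\xi=1$, as it does when $p\nmid M$. Then for every admissible $p$-group $\Delta$ of level $Q_0$,
$$ \Fitt_{\cO[\Delta]}(X_{\Delta,Q_0})\cdot\bO[\Delta]=\theta_{\Delta,Q_0}\cdot\bO[\Delta]. $$
\end{thm}
\begin{proof}
If $p\nmid M$, the right side of the inequality is $0$ for $\xi=1$, so equality holds. In general the hypothesis says that $\mu=0$ in Theorem \ref{mc}.

Reduce modulo $\varpi$ and the augmentation ideal of $\Delta$. Both $\theta^\Delta_\infty$ and $x^\Delta_\infty$ become a unit times the non-zero element $\bar x_\infty\prod_{\ell\in Q_0}\bar P_\ell$. In particular $\theta^\Delta_\infty$ is not a zero divisor in $\Lambda[\Delta]/\varpi$.

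By Proposition \ref{onesided}, $x^\Delta_\infty=y\,\theta^\Delta_\infty$ with $y\in\Lambda[\Delta][1/p]$. The previous paragraph shows first that $y\in\Lambda[\Delta]$, and then that $y$ is a unit.

Specialise as at the end of the proof of Theorem \ref{mc}. The Euler factors at $Q^1\cup Q^2$ have non-zero reduction, so they are not zero divisors and can again be cancelled. We find that $\theta_{\Delta,Q_0}$ and $x_{\Delta,Q_0}$ generate the same ideal of $\widehat\cO[\Delta]$. This ring is faithfully flat over $\bO[\Delta]$.
\end{proof}

\begin{cor} \label{formula}
Suppose that $p\nmid M$. Then $\Sel(1)=0$, and for every admissible $\xi$ of $p$-power order,
$$ v\left(\frac{L(1,\Pi\otimes\xi)}{L(1,\Pi)}\right)=v(\Sel(\xi))+\sum_{w\mid\mathrm{cond}(\xi)}v\big(H^0(E_w,V(\xi)/T(\xi))\big). $$
\end{cor}
\begin{proof}
Let $\Delta$ be the image of $\xi$, and let $Q_0$ be its set of ramified primes. Evaluate Theorem \ref{equivariant} at $\xi$. By base change for $C_{\Delta,Q_0}$, the left side of the formula is the valuation of the Selmer group of $V(\xi)/T(\xi)$ relaxed at $Q_0$.

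The group $H^1_f(E,T'(\xi^{-1}))$ is torsion free. It has rank zero, because $\Sel(\xi)$ is finite and the Euler characteristic vanishes. By Poitou--Tate duality, the quotient of the relaxed group by $\Sel(\xi)$ is therefore $\bigoplus_{w\mid Q_0}H^1(E_w,V(\xi)/T(\xi))$. At these places $V(\xi)$ has no cohomology and $H^2(E_w,V(\xi)/T(\xi))=0$. So each summand has the same length as the corresponding $H^0$.
\end{proof}

\begin{rmk}
For a general $\xi$, Theorem \ref{mc} identifies the defect in Theorem \ref{bound} with the $\mu$-invariant of the patched $L$-value of $\Pi\otimes\xi$. We have not determined this invariant. It vanishes whenever $L(1,\Pi\otimes\xi)/\Omega$ is a $p$-adic unit, and Theorem \ref{equivariant} then applies to $\Pi\otimes\xi$ as well. \lozengeend
\end{rmk}

\end{document}
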